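\documentclass{amsart}
\usepackage{amsthm,amssymb,enumitem}
\usepackage{hyperref}
\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathcal{T}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\sing}{sing}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Generic mean curvature flow beyond entropy two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53E10; Secondary 49Q20.}

\begin{document}

\begin{abstract}
We show that the mean curvature flow of a generic closed embedded hypersurface in $\R^4$ of entropy less than $3$ has only multiplicity one spherical and cylindrical singularities. The same holds in $\R^5$ below entropy $8/e$. In particular, the translating limit flows are bowls and flying wings. The main point is that planes of multiplicity two can be perturbed away. This step works in every dimension, with no assumption on convexity, topology or entropy.
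\end{abstract}

\maketitle

Huisken conjectured that a mean curvature flow (MCF) starting from a generic hypersurface develops only spherical and cylindrical singularities. Much is known about flows with this property. Hershkovits \cite{H} showed that in $\R^3$ their non-static translating limit flows are bowl solitons. The ancient flows asymptotic to necks were then classified in \cite{CHH,CHHW}, and Bamler and Lai \cite{BL} recently treated all cylinders in all dimensions. What remains is to show that the hypothesis of these theorems holds generically.

In $\R^3$ it does. This follows from the perturbation theory of Chodosh, Choi, Mantoulidis and Schulze \cite{CCMS1,CCS}, which builds on the work of Colding and Minicozzi \cite{CM}, and from the multiplicity one theorem of Bamler and Kleiner \cite{BK}. In $\R^4$ and $\R^5$, the best result we know of is due to Chodosh, Mantoulidis and Schulze \cite{CMS2}. Improving on \cite{CCMS2}, they prove the conjecture for hypersurfaces of entropy at most $2$.

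The number $2$ is the entropy of a plane of multiplicity two, and neither method handles this shrinker. The perturbation arguments use that an unstable shrinker crosses its own translates, which a plane does not. The argument of \cite{BK} uses the genus to count the necks joining two nearby sheets, and no such count is available in higher dimensions.

In this paper we pass this threshold. Let $M\subset\R^{n+1}$ be a smooth closed embedded hypersurface, and let $M_s$, $|s|<s_0$, be its parallel hypersurfaces. Spheres are counted among the cylinders $S^{n-j}\times\R^j$. Put
\[
\Lambda_3=3,\qquad \Lambda_4=8/e\approx 2.94 .
\]

\begin{theorem}\label{thm1}
Let $n\in\{3,4\}$ and suppose that $M$ has entropy less than $\Lambda_n$. Then for almost every small $s$, the level set flow of $M_s$ does not fatten, and all of its singularities are multiplicity one cylinders. Every non-static translating limit flow is a bowl soliton or a flying wing, possibly times a Euclidean factor.
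\end{theorem}

Theorem \ref{thm1} comes from a local statement with no assumption on $M$. Let $\M^s$ be the unit-regular integral Brakke flow starting from $M_s$ that is constructed in Section \ref{sec:app}.

\begin{theorem}\label{thm2}
Let $n\in\{3,4\}$. For almost every $s$, every singular point of $\M^s$ with Gaussian density less than $\Lambda_n$ is a multiplicity one cylindrical singularity.
\end{theorem}

The main ingredient is the following theorem. The density of a set of dyadic scales $2^{-k}$ means the density of the set of integers $k$.

\begin{theorem}\label{thm3}
Let $n\ge2$. For almost every $s$, the following holds at every point $X$ of $\M^s$ at positive time. For each $\alpha>0$ there is a set of dyadic scales, of lower density at least $1-\alpha$, such that:
\begin{enumerate}[label=(\roman*)]
\item no tangent flow at $X$ along these scales is a plane of multiplicity two;
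\item if $n\le6$ and $X$ has Gaussian density less than $3$, then every tangent flow along these scales is supported on a smooth embedded shrinker.
\end{enumerate}
\end{theorem}

\begin{remark}
We do not prove Huisken's conjecture in full. Our treatment of planes uses that there are exactly two sheets, and the counting in Section \ref{sec:count} does not apply to $S^{n-j}\times\R^j$ with multiplicity two when $j\ge2$. These restrictions determine $\Lambda_n$.
\end{remark}

Let us describe the proof. The derivative of the flows with respect to $s$ is a positive Jacobi field $\varphi$. For almost every $s$ it is integrable, so at \emph{every} point its local infimum grows at most polynomially as the scale tends to zero. Suppose the flow converges to a double plane at $X$. We compare it with a polynomial approximate solution through $X$, in the spirit of Almgren's center manifold, and play two facts against each other.
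\begin{enumerate}[label=\Alph*.]
\item At a scale where $\varphi$ has controlled growth, a gap between the two sheets cannot close. Relative to the scale, it must therefore grow.
\item The density at $X$ is exactly two. A relative monotonicity formula then shows that there is not enough area to pay for such growth.
\end{enumerate}
Hence at most scales the gap is negligible and the approximation improves. The gap then decays faster than any prescribed power of the scale. By a noncollapsing estimate it is at least $c/\varphi$, which contradicts integrability.

The noncollapsing estimate comes from the work of Andrews \cite{A}, Andrews, Langford and McCoy \cite{ALM}, and Brendle \cite{Br}. Positivity of the gap was used against multiplicity by White \cite{W00} and in \cite{BK}. Our final count, which compares the separation of the flows with the dimension of the spine, follows \cite{CMS1,CMS2}.

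Section \ref{sec:app} sets up the approximation, and Section \ref{sec:est} contains three estimates for Jacobi fields. Sections \ref{sec:reg} and \ref{sec:plane} prove parts (ii) and (i) of Theorem \ref{thm3}. Theorems \ref{thm2} and \ref{thm1} are proved in the last two sections.

\section{Approximation and good scales}\label{sec:app}

Throughout, $d=n+1$. We write $P(Y,r)$ for the backward parabolic ball, $P(r)=P(0,r)$, and $\Box=\partial_t-\Delta$ along a flow. The backward Gaussian centered at $Y$ is $\rho_Y$.

Let $u_0$ be a smooth nondecreasing function of the signed distance to $M$, equal to that distance on $\bigcup M_s$ and locally constant outside a slightly larger collar. Following Evans and Spruck \cite{ES}, let $u^\eps$ solve
\[
\partial_tu^\eps=\Big(\delta_{ij}-\frac{u^\eps_iu^\eps_j}{\eps^2+|Du^\eps|^2}\Big)u^\eps_{ij},\qquad u^\eps(\cdot,0)=u_0 .
\]
These functions are smooth and uniformly Lipschitz in space, and they converge locally uniformly to the level set solution $u$. The graphs
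\[
N^{\eps,s}_t=\{(x,z):u^\eps(x,t)=s+\eps z\}\subset\R^{d+1}
\]
are smooth MCFs. Their area ratios are uniformly bounded: at $t=0$ by the coarea formula, and later by Huisken's monotonicity formula. If $\nu$ is the upward normal, then
\[
\varphi=\eps^{-1}\langle\nu,\partial_z\rangle=(\eps^2+|Du^\eps|^2)^{-1/2}\ge c
\]
is a \emph{Jacobi field}, that is, $\Box\varphi=|A|^2\varphi$.

Choose a ball $B$ and a time $T$ with $\{|u|\le s_0\}\subset B\times[0,T)$. Since $\varphi\,d\mu=\eps^{-1}dx$,
\[
\int ds\int_0^T\!\!\int_{N_t^{\eps,s}\cap(B\times\R)}\frac{\varphi}{1+z^2}\le\pi T|B| .
\]
Call $s$ \emph{generic} if $\{u=s\}$ is a null set and, for some $\eps_i\to0$, the flows $N^i=N^{\eps_i,s}$ satisfy
\begin{equation}\label{L1}
\sup_i\int_0^T\!\!\int_{N^i_t\cap(B\times\R)}\frac{\varphi}{1+z^2}<\infty .
\end{equation}
By Fatou's lemma, almost every $s$ is generic. For generic $s$, pass to a subsequence so that the $N^i$ converge as Brakke flows. By \eqref{L1}, $\langle\nu,\partial_z\rangle\to0$ in $L^1_{\rm loc}$, so the limit is a product $\M^s\times\R$. The flow $\M^s$ is integral and unit-regular \cite{W05}, starts from $M_s$, and is supported in $\{u=s\}$. We identify its points with points of $\M^s\times\{0\}$.

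We often use the weighted monotonicity formula. If $w\ge0$ is bounded and $\Box w\le0$ on a smooth flow $N$, then $\int_{N_t}w\rho_Y$ is nonincreasing in $t$, and it is at least $w(Y)$ when $Y\in N$. If $w$ is a subsolution only in $P(Y,1)$, this holds at scale $\sigma$ up to an error $O(e^{-c/\sigma^2})$. Taking $w=(1-\varphi/\lambda)_+$ gives
\begin{equation}\label{mv}
\int_{N_t\cap\{\varphi<\lambda\}}\rho_Y\ge1-\varphi(Y)/\lambda .
\end{equation}

Fix a generic $s$ and a point $X$ of $\M^s$ at positive time. After passing to a further subsequence,
\[
\omega(r)=\lim_{i\to\infty}\ \sup_{N^i\cap P(X,r)}1/\varphi
\]
exists for every dyadic $r$. It is nondecreasing in $r$. The mass in $P(X,r)$ is at least $cr^{d+2}$, so \eqref{L1} gives
\begin{equation}\label{poly}
\omega(r)\ge c\,r^{d+2}.
\end{equation}

\begin{definition}
A dyadic scale $r$ is \textbf{$K$-good} at $X$ if $\omega(\theta r)\ge\theta^K\omega(r)$ for all dyadic $\theta\le1$.
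\end{definition}

\begin{lemma}\label{good}
Let $K>d+2$. Among $1,\dots,2^{-k}$, at most $\frac{d+2}{K-d-2}k+C_X$ scales are not $K$-good. If $r$ is $K_0$-good and $K>K_0$, then among $r,\dots,2^{1-k}r$ at most $\frac{K_0}{K-K_0}k$ scales are not $K$-good.
\end{lemma}

\begin{proof}
We prove the second statement. Choosing greedily, cover the scales that are not $K$-good by disjoint intervals of exponents on which $-\log_2\omega$ increases with average slope greater than $K$. If their total length is $l$, they end within $k+l$ steps of $r$. Thus $Kl\le K_0(k+l)$. The first statement follows in the same way from \eqref{poly}.
\end{proof}

Given $K$-good scales $r_j\to0$, move $X$ to the origin, rescale $r_j$ to $1$, choose $i=i(j)$ very large, and multiply $\varphi$ by a constant. We obtain smooth flows $N^j$, converging subsequentially to a tangent flow times $\R$, such that
\begin{equation}\label{norm}
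\varphi\ge1\ \text{ on }P(1),\qquad \limsup_{j\to\infty}\ \inf_{N^j\cap P(\theta)}\varphi\le C_K\theta^{-K}\ \text{ for all }\theta\in(0,1].
\end{equation}

\section{Three estimates for Jacobi fields}\label{sec:est}

In this section $N$ is a smooth properly embedded MCF in $\R^{d+1}$. For $p\in N_t$ put
\[
k^\pm(p)=\max\Big\{0,\ \sup_{q\in N_t\setminus\{p\}}\frac{\pm2\langle q-p,\nu(p)\rangle}{|q-p|^2}\Big\},\qquad \gamma=\frac1{k^++k^-}.
\]
The open balls of radius $\gamma(p)$ tangent at $p$ on the two sides miss $N_t$.

\begin{lemma}\label{reach}
If $a$ is a positive Jacobi field on an open subset of $N$, then $(\gamma a)^{1/2}$ is a viscosity supersolution of the heat equation there. Moreover $\gamma\varphi\ge c$ on $N^{\eps,s}$, with $c>0$ independent of $\eps$.
\end{lemma}

\begin{proof}
Let $\lambda_i$ be the eigenvalues of $A=D\nu$ at $p$. We claim that $k^\pm$ has a smooth lower support function $f^\pm$ at $p$ with
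\begin{equation}\label{andrews}
\Box f^\pm\le|A|^2f^\pm-2\sum_i\frac{(\nabla_if^\pm)^2}{k^\pm\pm\lambda_i},
\end{equation}
where the numerator vanishes whenever the denominator does. This is trivial if $k^\pm=0$.

If the supremum is attained at $q\ne p$, this is the computation of \cite{A,ALM,Br}. One moves $q$ together with $p$, identifying the tangent planes by the reflection that exchanges the two points. For $k=k^+$, with $\hat z=(q-p)/|q-p|$ and $w=\langle\hat z,\nu\rangle$, the result is
\[
\nabla_i\log f=\frac{(k+\lambda_i)\hat z_i}{w},\qquad\Box\log f=|A|^2-\sum_i\frac{(k^2-\lambda_i^2)\hat z_i^2}{w^2},
\]
which gives \eqref{andrews}.

Otherwise we have, say, $k^-=\lambda_1=\max\lambda_i$. The touching ball forces the cubic form $\nabla A$ to vanish on the top eigenspace. Take $f=A(E,E)/|E|^2$, where $E=e_1$ at $p$, $\nabla_jE=0$ for $j\ne1$, and $\nabla_1E=\sum_{\lambda_i<\lambda_1}\frac{\nabla_1A_{1i}}{\lambda_1-\lambda_i}e_i$. Then $\Box A=|A|^2A$ and the Codazzi equations give \eqref{andrews}.

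The two denominators add up to $k^++k^-$. Adding the two inequalities and using Cauchy--Schwarz gives $\Box\gamma\ge-|A|^2\gamma$ in the support sense. Hence
\[
\Box\log\gamma\ge-|A|^2+|\nabla\log\gamma|^2,\qquad \Box\log a=|A|^2+|\nabla\log a|^2,
\]
and the first statement follows.

At $t=0$, for points $p,q\in N^{\eps,s}_0$ over $x,x'$,
\[
\langle q-p,\nu(p)\rangle=\varphi(p)\big(u_0(x')-u_0(x)-Du_0(x)(x'-x)\big).
\]
So $\gamma\varphi\ge c$ initially. Weighted monotonicity for $(1-(\gamma\varphi/c)^{1/2})_+$ preserves this.
\end{proof}

The next estimate uses a test function of Ecker--Huisken type \cite{EH}.

\begin{lemma}\label{tilt}
For every $\alpha>0$ there is $\delta>0$ with the following property. Let $y$ be a Euclidean coordinate and $Y\in N$. If $|y|\le\delta$ and a Jacobi field satisfies $\varphi\ge1$ on $N\cap P(Y,1)$, then $|\nabla y|\le\alpha\varphi$ at $Y$.
\end{lemma}

\begin{proof}
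Suppose not. Choose a unit vector $e\perp\partial_y$ such that $a=\langle\nu,e\rangle$ equals $|\nabla y|$ at $Y$. Then $a\le|\nabla y|$ everywhere. Let $v=1/\varphi$ and $\psi=\log\varphi$. Let $\zeta\le1$ be a fixed cutoff with $\zeta(Y)=1$ that vanishes on the parabolic boundary. For $\lambda\in(0,1)$ consider, on $\{a>0\}$,
\[
G=\log a-\psi+\tfrac14v^2+Q,\qquad Q=\log\zeta+\lambda y^2/\delta^2 .
\]
At the maximum of $G$, each of $a,v,\zeta$ is at least $c\alpha$. There $\nabla\log a=b\nabla\psi-\nabla Q$, where $b=1+v^2/2$. Therefore
\begin{align*}
0\le\Box G&=(1-b)|A|^2+|\nabla\log a|^2-(b+v^2)|\nabla\psi|^2+\Box Q\\
&\le 10v^{-2}|\nabla Q|^2+\Box Q\le C(\alpha)+\big(80\lambda^2v^{-2}-2\lambda\big)\frac{|\nabla y|^2}{\delta^2}.
\end{align*}
Take $\lambda=(c\alpha)^2/80$. Since $|\nabla y|\ge c\alpha$, this is impossible for small $\delta$.
\end{proof}

\begin{lemma}\label{jacobi}
Let $N^j$ be smooth flows with Jacobi fields $\varphi_j\ge1$ in an open subset of spacetime. Suppose that all limit points of the $N^j$ lie on a smooth flow $\Sigma_t$. Then
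\[
\varphi_\infty(Y)=\inf\{\liminf\varphi_j(Y_j):Y_j\to Y\}\in[1,\infty],
\]
where subsequences are allowed, is a viscosity supersolution of $\Box\varphi=|A|^2\varphi$ on $\Sigma_t$.
\end{lemma}

No assumption is made here on the multiplicity or the smoothness of the convergence.

\begin{proof}
By Lemma \ref{tilt} at small scales, the tangent planes converge to those of $\Sigma_t$ along any sequence of points on which $\varphi_j$ is bounded.

Suppose $\log\varphi_\infty-\zeta$ has a strict finite local minimum at $Y$. Let $e=\nu_\Sigma(Y)$ and $\kappa\in(0,1)$, and extend $\tilde\zeta=\zeta-(1-\kappa)\log\langle\nu_\Sigma,e\rangle$ to the ambient space. On $N^j$ put $a=|\langle\nu,e\rangle|$. Then $\log\varphi_j-(1-\kappa)\log a-\tilde\zeta$ has local minima at points $Y_j\to Y$, at which $a\to1$. At these points $|\nabla\log a|=o(1)|A|$, so for large $j$
\[
\Box\tilde\zeta\ge\kappa|A|^2+|\nabla\log\varphi_j|^2-(1-\kappa)|\nabla\log a|^2\ge(1-\kappa)|\nabla\tilde\zeta|^2 .
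\]
On any flow, $\Box\tilde\zeta=\partial_t\tilde\zeta-\operatorname{tr}_{TN}D^2\tilde\zeta$, which passes to the limit. Thus $\Box\zeta\ge(1-\kappa)(|A_\Sigma|^2+|\nabla\zeta|^2)$ at $Y$. Let $\kappa\to0$.
\end{proof}

\section{Regularity of tangent flows}\label{sec:reg}

Let $F$ denote Gaussian area. Let $L=\Delta-\frac12x\cdot\nabla+|A|^2+\frac12$, and let $\mu(U)$ be the top of the Dirichlet spectrum of $L$ on $U$. We use the following results.

\begin{enumerate}[label=(R\arabic*)]
\item A nonzero $F$-stationary integral varifold has $F\ge1$, and its densities are at most $F$. The supports of any two such varifolds intersect \cite[Appendix C]{CCMS1}.
\item A \emph{classical singularity} is a singular point near which the support consists of three or more $C^{1,\alpha}$ half-sheets meeting along a common boundary. A stationary integral $k$-varifold of codimension one, with stable regular part and no classical singularities, is smooth outside a set of dimension at most $k-7$. Sequences of such varifolds with bounded mass subconverge in this class, smoothly with multiplicity on the regular part \cite{Wi}.
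\item Near a point of density less than $2$, the singular set of a stationary integral $k$-varifold consists of a $C^{1,\alpha}$ manifold of triple junctions and a closed set of dimension at most $k-2$ \cite{Si}. The sheets are analytic up to the junction \cite{KNS}.
\end{enumerate}

We may apply (R2) to $F$-stationary varifolds with $\mu\le C$ on the regular part. Indeed, the product with a line is stable for the weight $e^{-|x|^2/4+cz}$ once $c^2/4\ge C$. For $n$-dimensional shrinkers with $n\le6$, and for their products with lines, the singular set is then empty.

\begin{proposition}\label{smooth}
Let $n\le6$ and let $X$ have density less than $3$. Every tangent flow at $X$ along $K$-good scales is a smooth connected embedded shrinker with $\mu\le K+\frac12$, taken with multiplicity one or two.
\end{proposition}

\begin{proof}
Let $N^j\to\sqrt{-t}\,\Sigma$ be as in \eqref{norm}, where $\Sigma$ includes the factor $\R$. Put $\tau=-\log(-t)$ and $f(x,\tau)=\varphi_\infty(e^{-\tau/2}x,-e^{-\tau})$. By Lemma \ref{jacobi}, on each compact subset of $\reg\Sigma$ and for large $\tau$,
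\[
f\ge1,\qquad\partial_\tau f\ge(L-\tfrac12)f .
\]
Call a component $U$ of $\reg\Sigma$ \emph{slow} if $\liminf_{\tau\to\infty}\tau^{-1}\log\inf_{U'}f(\cdot,\tau)\le K$ for a small ball $U'\Subset U$. By the comparison principle, the choice of $U'$ is irrelevant. Comparison with Dirichlet eigenfunctions gives $\mu(U)\le K+\frac12$ for slow $U$.

Apply \eqref{mv} at a point given by \eqref{norm} with $\theta=e^{-\tau/2}/\tau$. We get, as $j\to\infty$ and then $\tau\to\infty$,
\begin{equation}\label{goodmass}
\text{the Gaussian area of $\{\varphi<e^{3K\tau/4}\}$ at time $\tau$ is at least $1-o(1)$.}
\end{equation}

\begin{claim}
No classical singularity of $\Sigma$ lies on the boundary of a slow component.
\end{claim}

\begin{proof}
Let $Y$ be a spacetime point on such an edge, with $\tau$ large. The tangent cone at $Y$ is a non-planar stationary union of at most five half-planes, counted with multiplicity. Write $x=(x',x'')$, with $x''$ along the edge. By stationarity, at most two half-planes have multiplicity greater than one, and they are not opposite. So some linear function $l(x')$ satisfies $l\le-2|x'|$ on them.

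Rescale about $Y$ so that the flow is very close to this cone. On the set $|x'|,|x''|\le1$, $-1\le t\le a$, consider
\[
b=l(x')+|x'|^2+\frac{t-|x''|^2}{2d}+a .
\]
It is a subsolution on every MCF. If $a>0$ is small, then on the parabolic boundary $b$ is positive only near compact subsets of the open half-planes of multiplicity one. The convergence is smooth there \cite{W05}, so $\gamma\varphi\ge c$ there. By Lemma \ref{reach}, $(\gamma\varphi)^{1/2}\ge cb$ throughout.

On the other hand, $\gamma\to0$ along any sequence converging to $Y$, because the cone is not squeezed between two tangent balls. Hence $\varphi_\infty(Y)=\infty$. This holds along the edge at all late times. Comparison on a half-sheet, with arbitrarily large boundary values on the edge, shows that $f\equiv\infty$ on every adjacent component at late times.
\end{proof}

If all components are slow, the proposition follows from the Claim, (R2) and (R1). Suppose that some component $U_0$ is not slow.

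We first split $\Sigma$. The function $\psi=\log(1+\varphi)$ satisfies $\Box\psi\ge|\nabla\psi|^2$. Testing this inequality for $\min\{\psi,K\tau_0\}$ with a cutoff gives, on each compact set in the rescaled variables,
\[
\int_{\tau_0}^{\tau_0+1}\!\!\int_{\{\psi<K\tau_0\}}|\nabla\psi|^2\le C\tau_0 .
\]
Let $\tau_0\to\infty$, with $j\to\infty$ much faster. By the coarea formula, we can choose times in $[\tau_0,\tau_0+1]$ and levels $\lambda\in[0.8K\tau_0,0.9K\tau_0]$ such that the $(d-1)$-dimensional measure of $\{\psi=\lambda\}$ tends to zero locally. We can also arrange that the rescaled velocity tends to zero in $L^2_{\rm loc}$ at these times.

By Allard's compactness theorem \cite{Al}, the sets $\{\psi<\lambda\}$ and $\{\psi>\lambda\}$ subconverge to $F$-stationary integral varifolds $\Sigma_1$ and $\Sigma_2$, with $\Sigma=\Sigma_1+\Sigma_2$. The first is nonzero by \eqref{goodmass}, and the second is nonzero because of $U_0$. By (R1), both have $F<2$.

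By (R3), outside a closed set of dimension at most $d-2$, the support of $\Sigma$ is locally a finite union of analytic minimal sheets and half-sheets. Two such sheets that are tangent along a hypersurface coincide. Hence $\sing\Sigma$ has zero $\mathcal H^d$-measure, and $\mathcal H^{d-1}$-almost every singular point is classical. A compact subset of $\reg\Sigma$ therefore carries all but $\frac12$ of the Gaussian area, and \eqref{goodmass} yields a slow component $U$. By the Claim, $\mathcal H^{d-1}(\partial U)=0$.

It follows that $U$, with its multiplicity, is $F$-stationary. So is the rest $\Sigma'$ of $\Sigma$, whose support meets $\overline U$ only in $\partial U$. Near a point where $\overline U$ is smooth, this null intersection splits $\Sigma'$ into two stationary parts, one on each side. By the strong maximum principle \cite{SW}, they do not touch $\overline U$.

Thus the regular part of $\overline U$ is exactly $U$. By (R2), $\overline U=U$, so $\Sigma'$ is disjoint from $\overline U$. By (R1), $\Sigma'=0$. Hence $U_0=U$, a contradiction.
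\end{proof}

\section{Planes of multiplicity two}\label{sec:plane}

In this section $n$ is arbitrary, and $X=0$ is a point of density exactly $2$. All Gaussian density ratios centered near $X$, at small scales, are then less than $5/2$, also on $N^i$ for large $i$. Put $\ell=d+3$.

\subsection*{A relative monotonicity formula}
Choose Euclidean coordinates $x=(x',y)\in\R^d\times\R$ and a polynomial $q(x')$ of degree at most $\ell+1$ with $q(0)=0$ and $Dq(0)=0$. There is a unique polynomial $f(x',t)$ of parabolic degree at most $\ell+1$, with $f(\cdot,0)=q$, which solves graphical MCF modulo terms of parabolic degree at least $\ell$. Let $\Gamma$ be its graph.

We call $(\Gamma,\delta)$ \emph{admissible at scale $r$} if $r\le\delta\le\delta_0$ and $|D^kq(0)|\le(\delta/r)^{k-1}$ for $2\le k\le\ell+1$. Here $\delta_0$ is a small constant. The pair $(\Gamma,\theta\delta)$ is then admissible at scale $\theta r$.

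Rescale $r$ to $1$ and pass to the variables $x/\sqrt{-t}$ and $\tau=-\log(-t)$. Flows now move with velocity $V=\vec H+x^\perp/2$. We keep the letters $f$ and $\delta$ for the rescaled quantities, so $\delta(\tau)=\delta(0)e^{-\tau/2}$. The coefficients of $f$ are $O(\delta)$, and $\Gamma$ solves the rescaled flow up to an error
\[
\mathrm{res}=C\delta^{\ell+1}(1+|x|)^C .
\]
All integrals are cut off smoothly at radius $\delta^{-\beta}$. We take $\beta>0$ so small that every term $O(\delta)(1+|x|)^C$ below is at most $\delta^{1/2}$. The cutoff produces errors $O(\exp(-c\delta^{-2\beta}))$, which we omit.

Let $\rho'=(4\pi)^{-d/2}e^{-|x'|^2/4}$ and $\dv'W=\dv W-\frac12x'\cdot W$. Define
\[
\eta=y-f,\qquad W=\frac{Df}{1+|Df|^2},\qquad
\Phi=\frac{\rho'\,e^{-\eta^2/4}\,(1+\eta\dv'W)}{\sqrt{1+|Df|^2}} .
\]
On a hypersurface put $H_\Phi=\vec H-\nabla^\perp\log\Phi$. Let $\nabla\eta$ be the tangential gradient; its norm is comparable to the tilt relative to $\Gamma$. Set
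\[
D=\int\Phi-2,\qquad h^2=\int\eta^2\Phi,\qquad \mathfrak t^2=\int|\nabla\eta|^2\Phi,\qquad \mathfrak d^2=\int|H_\Phi|^2\Phi .
\]

\begin{lemma}\label{mono}
Along a smooth flow,
\begin{align}
\partial_\tau D&\le-\tfrac12\mathfrak d^2+C\delta^{1/2}(h^2+\mathfrak t^2)+C\delta^{2\ell+2},\label{a}\\
\partial_\tau h^2&\le Ch\mathfrak d+C\delta^{1/2}(h^2+\mathfrak t^2)+C\delta^{2\ell+3/2},\label{b}\\
\partial_\tau h^2&\le-\mathfrak t^2+Ch^2+C\delta^{2\ell+2}.\label{c}
\end{align}
Moreover, with $\nu_y=\langle\nu,\partial_y\rangle$,
\begin{equation}\label{d}
\int\Phi\le\int\rho'|\nu_y|+C\mathfrak t^2+C\delta^{1/2}(h^2+\mathfrak d^2).
\end{equation}
\end{lemma}

\begin{proof}
For an ambient vector field $Y$ put $\mathcal D_Y=\dv_NY+Y\cdot D\log\Phi$. Then
\begin{equation}\label{fv}
\int\mathcal D_Y\Phi=-\int(H_\Phi\cdot Y)\Phi .
\end{equation}
Write the slope of a non-vertical tangent plane as $Df+\sigma$. Let $\mathcal Q$ denote any function of the point and the plane that is bounded by $C\delta^{1/2}(\eta^2+|\nabla\eta|^2)$.

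For a horizontal field $Z(x')$ that is $O(\delta^{1/2})$ in $C^1$, the field $\hat Z=\eta\,(Z,Df\cdot Z)$ is tangent to the level sets of $\eta$. Taylor expansion in $(\eta,\sigma)$ gives
\[
\mathcal D_{\hat Z}=\eta\dv'Z+\sigma\cdot Z+\mathcal Q .
\]
Similarly,
\[
\frac{\Phi}{\rho'|\nu_y|}=e^{-\eta^2/4}\big(1+\eta\dv'W+\sigma\cdot W+O(|\sigma|^2)+\mathcal Q\big).
\]
It follows that $\Phi(1-\mathcal D_{\hat W})\le\rho'|\nu_y|+(C|\nabla\eta|^2+\mathcal Q)\Phi$ for small $\sigma$. This inequality is trivial for the remaining planes, and with \eqref{fv} it proves \eqref{d}. The expansion also shows that the first variation of $\int\Phi$ vanishes at $\Gamma$. So $H_\Phi=0$ on $\Gamma$.

Let $U=D\log(\Phi e^{|x|^2/4})=O(\delta^{1/2})$, so that $V=H_\Phi+U^\perp$. Let $Y=f_\tau\partial_y$. By \eqref{fv},
\[
\partial_\tau D=-\mathfrak d^2-\int H_\Phi\cdot(U-Y)\,\Phi+\int\big(\partial_\tau\log\Phi+\mathcal D_Y\big)\Phi .
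\]
On $\Gamma$, both $U^\perp$ and $Y^\perp$ equal $V$ up to $\mathrm{res}$. Hence, for any point and plane,
\begin{equation}\label{UY}
|(U-Y)^\perp|\le C\delta^{1/2}(|\eta|+|\nabla\eta|)+C\,\mathrm{res}.
\end{equation}
Since $\eta_\tau+Y\cdot D\eta=0$, we also have, with $\xi=Df+\sigma$,
\begin{align*}
\partial_\tau\log\Phi+\mathcal D_Y
&=\eta\dv'W_\tau+Df_\tau\cdot\Big(\frac{\xi}{1+|\xi|^2}-W\Big)+\mathcal Q\\
&=\eta\dv'W_\tau+\sigma\cdot W_\tau+\mathcal Q=\mathcal D_{\widehat{W_\tau}}+\mathcal Q .
\end{align*}
Now \eqref{fv} and Cauchy--Schwarz give \eqref{a}.

Next,
\[
\partial_\tau h^2=\int\Big(2\eta\,(\eta_\tau+V\cdot D\eta)+\eta^2(\partial_\tau\log\Phi-H_\Phi\cdot V)\Big)\Phi .
\]
The last bracket is at most $C\delta^{1/2}$. Also $\eta_\tau+V\cdot D\eta=H_\Phi\cdot D\eta+(U-Y)^\perp\cdot D\eta$. With \eqref{UY}, this proves \eqref{b}.

Finally, apply \eqref{fv} to $\eta D\eta$. The function $\mathcal D_{D\eta}$ vanishes on $\Gamma$, and so is $O(|\eta|+\delta^{1/2}|\nabla\eta|)$. Thus
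\[
\int2\eta\,(H_\Phi\cdot D\eta)\Phi\le-\tfrac32\mathfrak t^2+Ch^2,
\]
which proves \eqref{c}.
\end{proof}

For an admissible pair, define the \emph{excess} of $\M^s\times\R$ at the corresponding scale by
\[
E=h+(D_+)^{1/2}+\delta^{\ell+1/2}.
\]

\begin{lemma}\label{growth}
Let $(\Gamma,\delta)$ be admissible at scale $r$, rescaled to $1$, with excess $E$. Then the excess of $(\Gamma,\theta\delta)$ at scale $\theta$ is at most $C(1+\log\frac1\theta)^{1/2}E$. For each $\tau_1$ and all large $i$, the flow $N^i$ satisfies $\int_0^{\tau_1}\mathfrak d^2\le CE^2$. In the variables $(x,t)$, it also satisfies
\begin{equation}\label{height}
|\eta|\le CE\,e^{C|x|^2}\qquad\text{for }|x|\le\tfrac12\delta^{-\beta},\ -\tfrac12\le t\le0 .
\end{equation}
\end{lemma}

\begin{proof}
On $N^i$ let $S=\sup_{[0,\tau_1]}h^2/(1+\tau)$ and $I=\int_0^{\tau_1}\mathfrak d^2$. Write $\delta=\delta(0)$. Multiplying \eqref{c} by $\delta(\tau)^{1/2}$ and integrating gives
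\[
\int_0^{\tau_1}\delta(\tau)^{1/2}(h^2+\mathfrak t^2)\le C\delta^{1/2}S+C\delta^{2\ell+1}.
\]
Then \eqref{b} and \eqref{a} yield
\[
S\le C\big(h(0)^2+I+\delta^{2\ell+1}\big),\qquad I+2D(\tau_1)\le2D(0)+C\delta^{1/2}S+C\delta^{2\ell+1}.
\]
Let $i\to\infty$. On the limit flow, $D(\tau_1)\to0$ as $\tau_1\to\infty$, \emph{because the density at $X$ is $2$}. Absorbing $\delta^{1/2}S$, we bound $I$, $S$ and $D(\tau_1)$ by $CE^2$ for every $\tau_1$.

In the variables $(x,t)$ we have
\begin{equation}\label{boxeta}
|\Box\eta|\le C\delta^{1/2}|\nabla\eta|+\mathrm{res}.
\end{equation}
Hence $\Box|\eta|^{3/2}\le|\eta|^{3/2}+C\,\mathrm{res}^{3/2}$. Apply weighted monotonicity from time $-1$, and then H\"older's inequality. Since $\int_{N_{-1}}\rho_{(x,t)}^4\rho_0^{-3}\le Ce^{C|x|^2}$, this gives \eqref{height}.
\end{proof}

\subsection*{Decay of the excess}

\begin{proposition}\label{decay}
There is a dyadic $\theta<1$ with the following property. For every $K$ there is $E_0>0$ such that, if $r$ is $K$-good and some admissible pair at scale $r$ has excess $E\le E_0$, then some admissible pair at scale $\theta r$ has excess at most $\theta^{\ell-1/2}E$.
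\end{proposition}

\begin{proof}
Consider $K$-good scales $r_j$ with excesses $E=E_j\to0$. Note that $\delta\to0$ and that $E\ge r_j^{\ell+1/2}$. Let $N^j$ be as in \eqref{norm}, with $i(j)$ so large that errors of approximation are $o(E)$. These flows converge to the static plane $\{y=0\}$ with multiplicity two. By Lemma \ref{growth} and \eqref{c}, the integrals of $\mathfrak t^2$ and $\mathfrak d^2$ over bounded intervals of $\tau$ are $O(E^2)$.

\medskip\noindent\textbf{Step 1: two sheets.}
This step is a parabolic form of the argument in Allard's integrality theorem \cite{Al}. Work on a compact time interval in $(-\frac12,0)$, and in the region
\[
\Omega=\{|x|^2\le c\log(1/E)\}.
\]
There $|\eta|\le E^{1/2}$ by \eqref{height}, and the density ratios at scales at most $1$ are less than $5/2$. Put $R=1/\log(1/E)$. Call $p\in N^j\cap\Omega$ \emph{$\alpha$-tame} if
\[
\iint_{P(p,\sigma)}\big(|\nabla\eta|^2+R|H_\Phi|^2\big)\le\alpha\sigma^{d+2}\qquad\text{for all }\sigma\le R .
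\]
The weight $\Phi$ is almost constant on these balls. By Vitali's lemma and the area bounds, the $\Phi$-measure in spacetime of the points that are not tame is at most
\begin{equation}\label{vitali}
C\alpha^{-1}\int(\mathfrak t^2+R\,\mathfrak d^2)\,d\tau ,
\end{equation}
where the integral is over a slightly larger time interval.

Rescale about a tame point by any $\sigma\le R$. As $\alpha\to0$ and $j\to\infty$, the tilt and the mean curvature tend to zero in $L^2$. So the rescaled flow is close, up to its final time, to a static union of horizontal planes with integer multiplicities.

Fix a small $\alpha$. Suppose two tame points lie on a vertical line at the same time, at distance $G$. They produce two planes at scale $G$. By the density bound, each has multiplicity one and there is no other plane nearby. By \cite{W05}, the flow there consists of two smooth, nearly flat graphs. Since $N^j_t$ bounds a region, the two normals are nearly opposite. Also
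\begin{equation}\label{gap}
G/C\le\gamma\le CG\qquad\text{at both points.}
\end{equation}
There is no third tame point on the line. Indeed, by monotonicity the closest two of three such points would contribute density almost $2$ at all larger scales, and the third would raise it to almost $3$.

The limit has multiplicity two. Hence, on compact sets, all but $o(1)$ of the mass consists of such pairs. The parts $\{\nu_y>0\}$ and $\{\nu_y<0\}$ each converge to the plane with multiplicity one.

\medskip\noindent\textbf{Step 2: the gap is $o(E)$.}
We claim that, for each $c_1>0$, the measure of $\{\gamma\ge c_1E\}\cap P(\frac12)$ tends to zero. Suppose not, along a subsequence.

By Lemma \ref{tilt}, there are $K_j\to\infty$ such that $|\nu_y|\to1$ uniformly on $\{\varphi\le K_j\}\cap P(\frac12)$. With $c_2>0$ small, define
\[
Z^\pm=\min\Big\{1,\ \Big(\frac{\gamma|\nu_y|}{c_2E}\Big)^{1/2}+\frac{\varphi}{K_j}\Big\}\quad\text{where }\pm\nu_y>0,
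\]
and $Z^\pm=1$ elsewhere. Since $|\nu_y|$ is a Jacobi field where it is positive, Lemma \ref{reach} shows that $Z^\pm$ are supersolutions. The tilt tends to zero on $\{Z^\pm<1\}$. So the lower limits $Z^\pm_\infty$, defined as in Lemma \ref{jacobi}, are supersolutions of the heat equation on the plane.

By \eqref{gap}, both $Z^+$ and $Z^-$ equal $1$ at both points of a tame pair that meets $\{\gamma\ge c_1E\}$. Let $\vartheta$ be the weak limit of the characteristic functions of the projections of such pairs. Let $Y$ be a Lebesgue point of $\vartheta$ with $\vartheta(Y)>0$.

Apply weighted monotonicity to $1-Z^\pm$ at points converging to $Y$, and average over small scales. This function is supported where $\pm\nu_y>0$, a part that has multiplicity one. Therefore $1-Z^\pm_\infty(Y)\le1-\vartheta(Y)$. By the strong minimum principle, $Z^\pm_\infty\ge c_3>0$ at all points of negative time near the origin.

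Fix a large constant $L_0$, and then a small $\sigma$. By Lemma \ref{growth} at scale $2\sigma$,
\[
|\eta|\le C(L_0)\,\sigma\big(\log\tfrac1\sigma\big)^{1/2}E\qquad\text{on }B_{L_0\sigma}\times[-2\sigma^2,-\sigma^2].
\]
By \eqref{gap}, a similar bound holds for $\gamma$ on all but $o(1)$ of the mass there. If $\sigma$ is small, the bound on $Z^\pm_\infty$ forces $\varphi\ge c_3K_j/4$ at these points. By \eqref{mv}, $\varphi\to\infty$ uniformly on $P(\sigma/2)$. This contradicts \eqref{norm}.

\medskip\noindent\textbf{Step 3: the height is caloric in the limit.}
Let $g=\eta/E$, which is locally bounded by \eqref{height}. Pass to a subsequence so that the measures $g\,d\mu\,dt$ converge to $2\bar g\,dx'dt$.

For $\kappa>0$, the functions $w=\kappa^{-1}\pm g+\kappa g^2$ are positive. By \eqref{boxeta}, they satisfy $\Box w\le o(1)e^{C|x|^2}$.

Let $\alpha\to0$ slowly. Let $p_j\to Y$, with $Y$ in the interior of $P(\frac12)$, be $\alpha$-tame points whose partners are at distance $o(E)$. By Step 2, such points carry all but $o(1)$ of the mass. At scale $E$ about $p_j$, the flow converges to a double plane through $p_j$. So the integral of $w\rho_{p_j}$ at that scale is $2w(p_j)+o(1)$.

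Apply weighted monotonicity from scale $E$ to a small fixed scale $\sigma$, and average over $\sigma$ in an interval. Let $j\to\infty$, and then $\kappa\to0$. Using both signs, we find that $g(p_j)$ converges to the corresponding average of $\int\bar g\rho_Y\,dx'$.

This limit is a caloric function of $Y$. Hence $g\to\bar g$ in measure, and $\bar g$ is caloric in $P(\frac12)$. It is bounded there by a constant independent of $K$. Lemma \ref{growth} gives $|\bar g|\le C\sigma(\log\frac1\sigma)^{1/2}$ on $P(\sigma)$, so $\bar g(0)=0$.

\medskip\noindent\textbf{Step 4: a better reference surface.}
Let $p$ be the parabolic Taylor polynomial of $\bar g$ of degree $\ell$. It is caloric. Rotate the coordinates to absorb the linear part of $Ep$, and add the rest of $Ep(\cdot,0)$ to $q$. This gives a pair $(\tilde\Gamma,\tilde\delta)$, admissible at scale $1$, with $\tilde\delta=C(\delta+E^{1/(\ell-1)})$. Up to polynomial weights in $x$,
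\[
\tilde\eta=\eta-Ep+o(E),\qquad H_{\tilde\Phi}=H_\Phi+O(E).
\]
Let $\theta$ be small. By Step 3, with \eqref{height} controlling the tails,
\[
\tilde h\le(C\theta^{\ell}+o(1))E\qquad\text{at the scales in }[\theta,4\theta].
\]
Since $\tilde\delta^{\ell+1}=o(E)$, inequality \eqref{c} gives $\int\tilde{\mathfrak t}^2d\tau\le(C\theta^{2\ell}+o(1))E^2$ over the scales in $[\theta,3\theta]$. Also $\int\tilde{\mathfrak d}^2d\tau=O(E^2)$ there.

Now use \eqref{d} and Step 1 for $\tilde\Gamma$, with a fixed $\alpha$, and average over the scales in $[\frac32\theta,2\theta]$. The tame points contribute at most $2$ to $\int\rho'|\nu_y|$, by the area formula. The other points of $\Omega$ contribute at most \eqref{vitali}. The complement of $\Omega$ contributes $O(E^{c/\theta^2})=o(E^2)$.

Thus the average of $\tilde D$ is at most $(C\theta^{2\ell}+o(1))E^2$. By \eqref{a}, the same bound holds at scale $\theta$. Finally, $(\theta\tilde\delta)^{\ell+1/2}\le C\theta^\ell E$.

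The new excess is therefore at most $(C\theta^\ell+o(1))E$, with $C$ independent of $K$ and $\theta$. Choosing $\theta$ small completes the proof.
\end{proof}

\begin{proposition}\label{noplane}
For generic $s$, any $X$ and any $K_0$, no tangent flow at $X$ along $K_0$-good scales is a plane of multiplicity two.
\end{proposition}

\begin{proof}
Suppose one is. Then $X$ has density $2$. Taking $\Gamma$ to be the plane, we find $K_0$-good scales $r_0$ with arbitrarily small excess.

Fix $K\gg K_0$ and descend from $r_0$ as follows. At a $K$-good scale, apply Proposition \ref{decay}. At any other scale, halve the scale and keep $\Gamma$; by Lemma \ref{growth}, this multiplies the excess by at most a constant $C$.

By Lemma \ref{good}, at every stage the halving steps account for a fraction at most $K_0/(K-K_0)$ of the dyadic scales traversed. So if $K$ is large, the excess at each scale $r$ that we reach is at most $(r/r_0)^{\ell-1}$ times the initial excess. In particular it stays below $E_0$, and the process continues indefinitely.

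By \eqref{height} and \eqref{gap}, for large $i$ we have $\gamma\le Cr^{\ell}$ on a subset of $N^i\cap P(X,r)$ of measure at least $cr^{d+2}$. By Lemma \ref{reach}, $\varphi\ge cr^{-\ell}$ on this set. Hence the integral of $\varphi$ over $P(X,r)$ is at least $cr^{d+2-\ell}=c/r$. As $r\to0$, this contradicts \eqref{L1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Take the $K$-good scales with $K$ large, and combine Lemma \ref{good} with Propositions \ref{smooth} and \ref{noplane}.
\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{sec:count}

Let $n\in\{3,4\}$. Shrinkers are now $n$-dimensional. The \emph{spine} of $\Sigma$ is the space of translations that preserve it, and $j(\Sigma)$ is the dimension of the spine.

We recall some facts about smooth complete embedded shrinkers of finite entropy \cite{CM}. If $\Sigma$ is not a plane, then $\mu\ge1$. If $H$ changes sign, then $\mu>1$. If it does not, then $\Sigma$ is a plane or a cylinder. Multiplicity one planes and cylinders are isolated among shrinkers, and if one tangent flow at a point is such a cylinder, then all are \cite{W05,CIM}.

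\begin{lemma}\label{spec}
There is $c_0\in(0,1]$ with the following property. Let $\Sigma$ be a smooth non-planar shrinker with multiplicity $m$, where $mF(\Sigma)<\Lambda_n$. If it is not a multiplicity one cylinder, then $2\mu(\Sigma)\ge j(\Sigma)+c_0$.
\end{lemma}

\begin{proof}
This is clear if $j\le1$. A cylinder with $j\ge2$ and $m\ge2$ has Gaussian area at least $2\sqrt{2\pi/e}>3$ when $n=3$, and at least $8/e$ when $n=4$. So the only remaining case is $n=4$ and $\Sigma=\Sigma_0\times\R^2$, where $\Sigma_0\subset\R^3$ is not a plane or a cylinder.

Suppose $\mu\to1$ along a sequence of such $\Sigma_0$. By (R2), a subsequence converges smoothly to a shrinker with $\mu\le1$, which is a plane or a cylinder. If the convergence had two sheets, their normalized difference would converge to a positive solution of $Lw=0$. This is impossible, since $\mu\ge\frac12$. So the multiplicity is one, contradicting isolation.
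\end{proof}

Call $(X,s)$ \emph{bad} if $s$ is generic and $X$ is a singular point of $\M^s$, of density less than $\Lambda_n$, which is not a multiplicity one cylindrical singularity. We must show that the values of $s$ occurring in bad pairs form a null set.

Fix a large $K$, to be chosen in terms of $n$ and $c_0$. By Propositions \ref{smooth} and \ref{noplane}, the tangent flows along the $K$-good scales of a bad pair form a compact set of smooth shrinkers with $\mu\le K+\frac12$. This set contains no plane of any multiplicity and no multiplicity one cylinder.

Divide the bad pairs into countably many classes, according to bounds on the density and on the distance of this set from the excluded shrinkers. By (R2), we may then assume that all these tangent flows lie in one compact family $\T$ of shrinkers to which Lemma \ref{spec} applies. Closeness of flows refers to a fixed metric for Brakke convergence on $t<0$.

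Suppose rescalings of $\M^s$ converge to a member $\Sigma$ of $\T$. On compact subsets of each of the two sides of $\sqrt{-t}\,\Sigma$, we eventually have either $u\ge s$ throughout or $u\le s$ throughout. We say that the \emph{type} is $+$ if $u\ge s$ on both sides, $-$ if $u\le s$ on both sides, and $0$ otherwise.

Since $\{u=s\}$ is null and $\T$ is compact, the type can be read off from the volume fraction of $\{u>s\}$ in a fixed large parabolic ball. It is therefore defined at every scale at which the flow is close to $\T$. In type $0$ the multiplicity is odd \cite{W09}, hence one.

For bad pairs $(X,s)$ and $(X',s')$ with $s<s'$, let $Y$ be the earlier of the points $X,X'$. Put
\[
\mathcal V(r)=\sup_{I\Subset(s,s')}\ \limsup_{\eps\to0}\ \sup_{P(Y,r)\cap\{u^\eps\in I\}}\big(\eps^2+|Du^\eps|^2\big)^{1/2}.
\]
This function is bounded and nondecreasing in $r$. Suppose the parabolic distance from $X$ to $X'$ is at most $r/C_1$, with $C_1$ large. By monotonicity, both flows meet $P(Y,r/2)$ at the time of $Y$. Integrating $Du^\eps$ along a segment between them gives
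\begin{equation}\label{sep}
s'-s\le r\,\mathcal V(r).
\end{equation}

\begin{lemma}\label{step}
Let $\Sigma\in\T$ and $j=j(\Sigma)$. For every sufficiently small dyadic $\theta$ there is $\delta>0$ with the following property. Let $\mathcal N$ be a set of bad pairs whose points have parabolic diameter at most $r/C_1$. Suppose that at scale $r$ they are all $\delta$-close to $\T$ and of the same type, and that one of them is $\delta$-close to $\Sigma$. Then:
\begin{enumerate}[label=(\alph*)]
\item the points of $\mathcal N$ can be covered by $C\theta^{-j}$ sets of diameter $\theta r/C_1$;
\item $\mathcal V(\theta r)\le\theta^{j-1+c_0/2}\,\mathcal V(r)$ for any two pairs of $\mathcal N$ with $s<s'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\delta\to0$ and rescale $r$ to $1$. Take two pairs, with $s\le s'$. Their flows subconverge to self-similar flows $\Sigma_t$ and $\Sigma'_t$, centered at the limits of the two points.

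\begin{claim}
The supports of the two flows coincide, and the centers differ by an element of the spine. If $s<s'$, the sets $\{s<u<s'\}$ converge into this support on compact subsets of negative time.
\end{claim}

\begin{proof}
If $s=s'$, the flows agree wherever both are defined, and the argument for type $\pm$ below applies. So let $s<s'$.

A side of $\Sigma_t$ on which $u\le s$ misses $\Sigma'_t$. A side of $\Sigma'_t$ on which $u\ge s'$ misses $\Sigma_t$. In type $\pm$ the supports therefore coincide, and in type $0$ each lies on one side of the other.

Let $t\to-\infty$ and use (R1) and the strong maximum principle. We see that the two shrinkers have the same support. So $\Sigma_t'$ is a translate of $\Sigma_t$ by some $(e,t_0)$, and does not cross it.

Expanding as $t\to-\infty$ shows that $\langle e,\nu\rangle$ does not change sign. It satisfies $Lw=\frac12w$, while $\mu\ge1$. So it vanishes, and $e$ lies in the spine.

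In type $\pm$, the coincidence of the supports now gives $t_0=0$. In type $0$, if $t_0\ne0$ then $H$ does not change sign. This would make $\Sigma$ a multiplicity one cylinder or a plane, which are excluded. So $t_0=0$ here too. Finally, in every type, each side has either $u\le s$ or $u\ge s'$.
\end{proof}

Applying the Claim to the reference pair and any other pair proves (a). It also shows that all the flows converge to the same support.

For (b), we may assume $\mathcal V(1)>0$. Take a point of $P(Y,\theta)$ that nearly realizes $\mathcal V(\theta)$, with $\eps$ very small. Consider the graph $N^{\eps,s''}$ through this point at height $z=0$. On its portion in the unit parabolic ball, $u^\eps$ stays in a compact subinterval of $(s,s')$. After multiplying $\varphi$ by $2\mathcal V(1)$, we thus have $\varphi\ge1$ there.

By the Claim, at negative times these graphs converge into $\Sigma_t\times\R$. So Lemma \ref{jacobi} applies. By Lemma \ref{spec}, there is a large compact domain $U\subset\Sigma\times\R$ with $2\mu(U)>j+c_0/2$. Comparison with its first eigenfunction gives
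\[
\varphi_\infty\ge c(U)\,\theta^{1-2\mu(U)}\qquad\text{on }B_{L_0\theta}\times\{t=-2\theta^2\},
\]
where $L_0$ is a large fixed constant. By \eqref{mv}, half of this bound holds on $P(\theta)$ for the approximating graphs. For small $\theta$, this proves (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
For each $\Sigma\in\T$, choose $\theta$ as in Lemma \ref{step}, so small that $C\theta^{c_0/4}\le\frac14$. Choose finitely many $\Sigma$ whose $\delta/2$-neighborhoods cover $\T$, and let $\delta_*$ be the least of their $\delta/2$.

After another countable subdivision, we may assume that there is a dyadic $r_0$ such that every bad pair is $\delta_*$-close to $\T$ at each $K$-good scale $r\le r_0$. We may also assume that the constant $C_X$ in Lemma \ref{good} is uniform, and that the bad points have diameter at most $r_0/C_1$.

We build a tree. Each node consists of a scale $r$, a nonempty set $\mathcal N$ of bad pairs of diameter at most $r/C_1$, and a number $w$ that bounds $r\mathcal V(r)$ for any two of its pairs. The root has scale $r_0$ and contains all the pairs.

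Given a node, split $\mathcal N$ into four parts. One consists of the pairs for which $r$ is not $K$-good, and the other three are sorted by type.
\begin{itemize}
\item Divide the first part into at most $C$ children of scale $r/2$, and give them the same $w$. Call this an \emph{exceptional} step.
\item Divide each other part, using Lemma \ref{step}, into at most $C\theta^{-j}$ children of scale $\theta r$. Give them the number $\theta^{j+c_0/2}w$.
\end{itemize}

Let $b$ be the number of exceptional steps leading to a node, and give the node the weight $w\,r^{-c_0/4}A^{-b}$. If $A=A(n)$ is large, each of the four parts carries at most a quarter of the weight of its parent.

Now stop each branch when its scale first falls below $\sigma$. The total weight of the terminal nodes is at most that of the root. By Lemma \ref{good}, a node of scale $r$ has
\[
b\le\frac{d+2}{K-d-2}\log_2\frac1r+C .
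\]
We choose $K$ so large that this gives $A^b\le Cr^{-c_0/8}$. Summing over the terminal nodes,
\[
\sum w\le C\sigma^{c_0/8}.
\]
By \eqref{sep}, the values of $s$ in a node lie in an interval of length $w$. Letting $\sigma\to0$ shows that they form a null set.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

For small $s$, the entropy of $M_s$ is less than $\Lambda_n$. By monotonicity, so is every Gaussian density of $\M^s$. By Theorem \ref{thm2}, for almost every such $s$, all singularities of $\M^s$ are multiplicity one cylinders.

Bamler and Lai \cite{BL}, using \cite{HW}, show that the innermost, outermost and level set flows can first differ only at a time when there is a singular point of another kind. So the level set flow of $M_s$ does not fatten.

They also show that every blow-up limit at a multiplicity one cylindrical singularity is empty, a plane, a cylinder, an ancient oval, a bowl soliton or a flying wing of \cite{HIMW}, up to Euclidean factors. Of these, only the last two are non-static translators. \qed

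\end{document}
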